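\documentclass[reqno,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\operatorname{err}}
\newcommand{\haz}{\operatorname{haz}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{The final size of the high-girth process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2018 Bohman and Warnke conjectured that the random greedy construction of an $n$-vertex partial Steiner triple system of girth larger than~$\ell$ leaves $n^{3/2+o(1)}$ pairs uncovered.

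We prove this conjecture in a sharp form: the number of uncovered pairs is typically $(1+o(1))c_\ell n^{3/2}$, with an explicit~$c_\ell$. The formula holds for all $\ell\le(1-\eps)\log\log n/\log\log\log n$, which is asymptotically its full range of validity. We also prove the corresponding formula for Steiner systems with arbitrary parameters. The main ingredient is a short spectral proof that the degrees in the process are self-correcting.
\end{abstract}

\section{Introduction}
A \emph{partial $(n,k,r)$-Steiner system} is a family of $k$-subsets of~$[n]$, called \emph{blocks}, that covers no $r$-set twice. It is a \emph{Steiner system} if it covers every $r$-set. For triple systems, where $(k,r)=(3,2)$, the \emph{girth} is the least $v\ge4$ such that some $v$ points carry $v-2$ or more triples.

In 1973 Erd\H{o}s~\cite{E} asked for Steiner triple systems of arbitrarily large girth. Bohman and Warnke~\cite{BW} and, independently, Glock, K\"uhn, Lo and Osthus~\cite{GKLO} solved the approximate version of this problem using the \emph{high-girth triple-process}. This starts with no triples and repeatedly adds a uniformly random triple among those that keep the girth above~$\ell$, until there is none. Random greedy constructions of this kind were later a main component in the complete solution by Kwan, Sah, Sawhney and Simkin~\cite{KSSS}, and in its extension to all Steiner systems by Delcourt and Postle~\cite{DP2}.

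These works leave open how long the process runs. This is one of two main problems at the end of~\cite{BW}. (The other, on the number of Pasch-free Steiner triple systems, was recently solved by Kwan and Pham~\cite{KP}.) We write \emph{whp} for `with probability $1-o(1)$'.

\begin{conjecture}[Bohman and Warnke, 2018]\label{conj:BW}
For every fixed $\ell\ge4$, the high-girth triple-process whp ends with $n^{3/2+o(1)}$ uncovered pairs.
\end{conjecture}

For $\ell\le5$ the process is random triangle removal. There the exponent $3/2$, predicted by Bollob\'as and Erd\H{o}s, was established by Bohman, Frieze and Lubetzky~\cite{BFL}. Joos and K\"uhn~\cite{JK} found the exponent for hypergraph removal processes. Starting from these analyses, OpenAI~\cite{OAI} and Keevash~\cite{K} recently obtained the asymptotic value $n^{3/2}/(2\sqrt2)$, and \cite{K} also treats hypergraph removal. For $\ell\ge6$, as far as we know, the best upper bound was the $n^{2-\beta_\ell}$ of~\cite{BW}, where $\beta_\ell>0$ is small, and there was no nontrivial lower bound.

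We prove Conjecture~\ref{conj:BW} and determine the leading constant. We also allow $\ell\to\infty$, a regime that Bohman and Warnke asked about. Let $\mathfrak F_\ell$ be the set of isomorphism types of inclusion-minimal partial Steiner triple systems of girth at most~$\ell$.

\begin{theorem}[Triple systems]\label{thm:triples}
Fix $\eps>0$ and let $4\le\ell\le(1-\eps)\log\log n/\log\log\log n$. Then whp the high-girth triple-process ends with $(1+o(1))c_\ell n^{3/2}$ uncovered pairs, where
\[
c_\ell:=\frac1{2\sqrt2}\exp\biggl\{\sum_{F\in\mathfrak F_\ell}\frac{3|F|}{|\mathrm{Aut}(F)|}\biggr\}.
\]
\end{theorem}

For example, $\mathfrak F_6$ consists of the Pasch configuration, and $c_6=\sqrt{\e/8}$. In the whole range of the theorem $c_\ell=n^{o(1)}$. The formula becomes false if $1-\eps$ is replaced by $1+\eps$; see Section~\ref{sec:concl}.

Theorem~\ref{thm:triples} is a special case of a result for all $k>r\ge2$. Put $b:=k-r$. Call a family of $j\ge2$ blocks \emph{dense} if its union has at most $bj+r$ points. Call a family \emph{$g$-sparse} if it has no dense subfamily with at most $g$ blocks. Thus the $2$-sparse families are the partial Steiner systems, and a triple system is $g$-sparse when its girth exceeds $g+2$. The \emph{high-girth process} adds uniformly random blocks subject to staying $g$-sparse, for as long as this is possible. For fixed~$g$, the results of Glock, Joos, Kim, K\"uhn and Lichev~\cite{GJKKL} and of Delcourt and Postle~\cite{DP1} give $g$-sparse families that miss at most $n^{r-c}$ of the $r$-sets, for some small $c>0$.

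Let $o_j$ be the number of minimal dense families of $j$ blocks that have union $[bj+r]$ and contain the block~$[k]$. Set
\[
\lambda_j:=\frac{(b!)^{j-1}o_j}{(b(j-1))!},\qquad
\Lambda_g:=\sum_{j=3}^g\lambda_j,\qquad
N:=\binom{n-r}{b},\qquad \kappa:=\binom kr-1 .
\]

\begin{theorem}[Main result]\label{thm:top}
Fix $k>r\ge2$ and $\eps>0$, and let $2\le g\le\frac{(1-\eps)\log\log n}{(r-1)\log\log\log n}$. Then whp the number of $r$-sets left uncovered by the high-girth process is
\[
(1+o(1))\binom nr\biggl(\frac{\e^{\Lambda_g}}{\kappa N}\biggr)^{1/\kappa}.
\]
\end{theorem}

For triples, counting labelled copies gives $\Lambda_{\ell-2}=\sum_{F\in\mathfrak F_\ell}6|F|/|\mathrm{Aut}(F)|$, so Theorem~\ref{thm:triples} follows.

The main difficulty is to follow the process until each uncovered $r$-set lies in only $n^c$ available blocks, with $c$ small. Even without a girth condition, this is done in~\cite{BFL,JK} by a long analysis of large families of subgraph counts. We keep their idea of following chains of blocks, but track only the total number of walks of each length from a given $r$-set. These counts satisfy an approximately linear system of equations. We close the system by showing that the spectrum of the walk matrix lies near $\{0,1,\dots,\kappa\}$, which needs only \emph{upper} bounds on subgraph counts. The proof does not use the theorems of~\cite{BFL,JK}, so the case $g=2$ includes a short new proof of their exponents for cliques.

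Several other ingredients are adapted from earlier work. The treatment of the early steps and the moment bounds for extensions follow~\cite{BW}. The analysis of the last steps follows Keevash~\cite{K} and OpenAI~\cite{OAI}, and so does the idea that chain counts give mixing in links and hence stability. They use this idea for one fixed hypergraph near the end of the process, whereas we use it to control the random evolution itself. The clustering of eigenvalues is familiar from high-dimensional expanders~\cite{DDFH,KO}, as is the approximate commutation of conditional expectations~\cite{GLL}. The only result we quote in proving Theorem~\ref{thm:top} is Freedman's inequality.

Section~\ref{sec:process} sets up the process and states our main technical result, which is proved in Section~\ref{sec:track}. Section~\ref{sec:last} deduces Theorem~\ref{thm:top}, and Section~\ref{sec:concl} discusses larger girth.

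\section{The high-girth process}\label{sec:process}
Let $k,r,\eps,g$ be as in Theorem~\ref{thm:top}, with $\eps<1$ and $n$ large. Implicit constants depend only on $k,r,\eps$. We call $r$-sets \emph{edges}, write $V(F)$ for the union of a family~$F$, and put $K:=\kappa+1$ and $\alpha:=b/\kappa$. Strict convexity gives
\begin{equation}\label{eq:convex}
\alpha\Bigl(\tbinom{r+a}r-1\Bigr)\le a\quad\text{for }0\le a\le b,\quad\text{with equality only for }a\in\{0,b\}.
\end{equation}
In particular $\alpha\le1/2$. We use the parameters
\[
\Gamma:=(\log n)^{1-\eps/2},\qquad
\delta:=\exp\Bigl\{-\frac{\log n}{(\log\log n)^2}\Bigr\},\qquad
\beta:=\frac1{400\kappa b},\qquad h:=n^{-k}.
\]
Note that $\delta^{-g}=n^{o(1)}$. The notation $O^*(X)$ denotes a quantity of absolute value at most $\delta^{-o(1)}X$, uniformly in all other variables. It absorbs the factors $g^{O(g)}$, $\e^{O(g\Gamma)}$ and $\e^{O((\log\log n)^4)}$.

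An \emph{obstruction} is a minimal dense family of between $3$ and $g$ blocks. The blocks of an obstruction~$F$ are edge-disjoint, and every nonempty proper subfamily $F_0$ satisfies
\begin{equation}\label{eq:minimal}
|V(F_0)|\ge b|F_0|+r,\quad\text{with equality only if }|F_0|=1.
\end{equation}
For $U\subseteq V(F)$ let $\phi_F(U):=|V(F)\setminus U|-b\,|\{B\in F:B\not\subseteq U\}|$.

\begin{lemma}\label{lem:phi}
If $U\subseteq V(F)$ contains a block of the obstruction~$F$, then $\phi_F(U)\le0$. Moreover, $\phi_F(U)\le-1$ unless $U\in F$ or $U=V(F)$.
\end{lemma}
\begin{proof}
Clearly $\phi_F(V(F))=0$. If $U\ne V(F)$ contains exactly $j$ blocks, then $\phi_F(U)\le bj+r-|U|$ since $F$ is dense. Now apply~\eqref{eq:minimal}.
\end{proof}

\subsection{Key variables}
Let $\cH$ be the current family of \emph{chosen} blocks. Let $E$ be the set of uncovered edges. Let $Q$ be the set of \emph{available} blocks, that is, blocks $B\notin\cH$ for which $\cH\cup\{B\}$ is $g$-sparse. For $e\in E$, $B\in Q$ and $1\le u\le g$ define
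\begin{align*}
Y_e&:=\{B'\in Q:e\subset B'\},\\
W_u(B)&:=\{\text{obstructions }F:\ B\in F\subseteq\cH\cup Q,\ |F\cap Q|=u+1\},\\
C_B&:=\{B'\in Q:\ F\cap Q=\{B,B'\}\text{ for some }F\in W_1(B)\}.
\end{align*}
Note that $W_g(B)$ is empty. The members of $C_B$ are the \emph{partners} of~$B$; this relation is symmetric. A block ceases to be available exactly when the process chooses one of its partners or covers one of its edges.

\subsection{Heuristic picture: Trajectories and their stability}
Define $a_j$ by letting $a_jN^{j-1}$ be the number of obstructions with $j$ blocks that contain a given block, and put $\psi(z):=\sum_{j=3}^ga_jz^{j-1}$. Obstructions on fewer than $bj+r$ points contribute $n^{-1+o(1)}$ at most, so $|a_j-\lambda_j|\le n^{-1+o(1)}$. The bound $o_j\le(bj+r)^{k(j-1)}/(j-1)!$ gives $\lambda_j\le(O(j^{r-1}))^{j-1}$. Hence
\begin{equation}\label{eq:Lambda}
\psi(1)=\Lambda_g+o(1)\le(\log n)^{1-\eps+o(1)}.
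\end{equation}
For $t\ge0$ define
\[
p:=\e^{-t},\qquad q:=\e^{-\psi(1-p)},\qquad D:=Np^\kappa q,\qquad
\psi_u:=\frac{\psi^{(u)}(1-p)}{u!},\qquad w:=p\psi_1 .
\]
Since $\psi_u\le2^g\psi(1)$, we have $g(\psi_u+1)\le\Gamma$ for all $u\ge0$. The derivatives with respect to~$t$ are
\begin{equation}\label{eq:deriv}
q'=-wq,\qquad D'=-(\kappa+w)D,\qquad \psi_u'=(u+1)p\psi_{u+1}.
\end{equation}

These functions come from the heuristic of~\cite{BW}. When a proportion $p$ of the edges is uncovered, a proportion $(1-p)/N$ of the blocks has been chosen. A given block would then complete about $\psi(1-p)$ obstructions on average, and none with probability about~$q$. This predicts $|Y_e|\approx D$, $|W_u(B)|\approx(pD)^u\psi_u$ and $|C_B|\approx wD$.

It is convenient to slow the process down. Step $i$ corresponds to time $t=ih$, and $\cH_i$ is the state at that step. To form $\cH_{i+1}$ we choose at most one block, each available block having probability~$h/D$. We do this until the last step $i_0$ at which $D\ge n^{b\beta}$, and then return to the original rule. The idle steps do not change the law of the final family. For $i\le i_0$ we have
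\begin{equation}\label{eq:p}
p\ge n^{-\alpha(1-\beta)}\qquad\text{and}\qquad t\le\log n.
\end{equation}

Define a vector $x$ and a symmetric matrix~$A$, both indexed by~$E$, by
\[
x_e:=\frac{|Y_e|}D-1,\qquad A_{ef}:=\frac{|Y_e\cap Y_f|}D\quad(e\ne f),\qquad A_{ee}:=0 .
\]
Then $A\mathbf1=\kappa(\mathbf1+x)$. To first order the errors obey $x'=-Ax$. Estimating $A$ by its row sums would allow them to grow like $p^{-\kappa}$, which is far too much. We shall instead show that $A$ is almost annihilated by the polynomial
\[
\Psi(z):=\bigl(z(z-1)\cdots(z-\kappa)\bigr)^{\lceil(\log\log n)^3\rceil}=:\sum_{j=0}^M\Psi_jz^j ,
\]
where $M$ is the degree of~$\Psi$. This suffices because $\Psi$ has no negative roots.

\begin{lemma}[Stability]\label{lem:stab}
Let $T\le\log n$, and let $y_0,\dots,y_M$ be bounded measurable real functions on $[0,T]$. Suppose that
\[
\Bigl|y_j(t)+\int_0^ty_{j+1}\Bigr|\le\eta\quad(j<M,\ t\le T)
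\qquad\text{and}\qquad
\Bigl|\sum_j\Psi_jy_j(t)\Bigr|\le\eta\quad(t<T).
\]
Then $y_0=O^*(\eta)$ on $[0,T]$.
\end{lemma}
\begin{proof}
Let $\theta_1,\dots,\theta_M\in[0,\kappa]$ be the roots of~$\Psi$. Let $z_j$ be the linear combination of $y_0,\dots,y_j$ whose coefficients are those of $\prod_{s\le j}(z-\theta_s)$. For $j<M$ the first hypothesis gives $z_j=v_j+\eta_j$, where
\[
v_j(t):=-\int_0^t(\theta_{j+1}z_j+z_{j+1})\qquad\text{and}\qquad|\eta_j|\le K^M\eta .
\]
Thus $v_j'=-\theta_{j+1}v_j-\theta_{j+1}\eta_j-z_{j+1}$ almost everywhere. As $\theta_{j+1}\ge0$, solving this equation yields
\[
\sup_{[0,T]}|z_j|\le(1+\kappa T)K^M\eta+T\sup_{[0,T)}|z_{j+1}|.
\]
We have $|z_M|\le\eta$ on $[0,T)$. Iterating gives $|y_0|=|z_0|\le(\log n)^{O(M)}\eta$.
\end{proof}

\subsection{Main technical result: Self-correction}
Call the state $\cH_i$ \emph{regular} if the following hold for all distinct $e,f\in E$, all $B\in Q$, and all $B'\in Q$ with $|B\cap B'|\le r$:
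\begin{itemize}
\item[(R1)] $|x_e|\le\delta$;
\item[(R2)] $|C_B|=(w\pm\delta^4)D$;
\item[(R3)] each of $Y_e\cap Y_f$, $Y_e\cap C_B$ and $C_B\cap C_{B'}$ has size at most $\delta^4D$.
\end{itemize}
We write $\|\cdot\|_\infty$ for the largest absolute row sum of a matrix.

\begin{theorem}[Main technical result]\label{thm:main}
With probability $1-n^{-\omega(1)}$, at every step $i\le i_0$ the state is regular, $|E|=(1+o(1))p\binom nr$, and $\|\Psi(A)\|_\infty=O^*(\delta)$.
\end{theorem}

\section{Tracking the process: Proof of Theorem~\ref{thm:main}}\label{sec:track}
Let $\cR_i$ be the event that $\cH_0,\dots,\cH_{i-1}$ are regular. A property holds \emph{throughout} if, with probability $1-n^{-\omega(1)}$, it holds at every step $i\le i_0$ for which $\cR_i$ occurs. If regularity holds throughout, then by induction all states up to~$i_0$ are regular with probability $1-n^{-\omega(1)}$.

The proof rests on three claims, which we prove in Section~\ref{sec:aux}. Given $B\in Q$ and~$u$, an \emph{overlap} is a triple $(B^*,F,F')$ with $B^*\in Q$, $F\in W_u(B)$, $F'\in W_1(B^*)$ and $F\ne F'$, such that the available block of $F'$ other than $B^*$ belongs to $F\setminus\{B\}$.

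\begin{claim}[Overlap estimates]\label{cl:overlap}
Throughout, for all $B\in Q$ and $1\le u<g$, each of the following is $O^*(n^{bu-1})$:
\begin{itemize}
\item[(a)] the number of $F\in W_u(B)$ that use a given point outside~$B$;
\item[(b)] the number of $F\in W_{u+1}(B)$ that contain a given $B^*\in Q\setminus\{B\}$;
\item[(c)] the number of overlaps with a given $B^*$, provided that $B^*=B$ or $|B^*\cap B|\le r$;
\item[(d)] the total number of overlaps with $B^*\in F$.
\end{itemize}
\end{claim}

\begin{claim}[Sparsity estimates]\label{cl:sparse}
Throughout, $|Y_e\cap Y_f|=O^*(n^{-\beta}D)$ for all distinct $e,f\in E$, and $|C_B|=O^*((p+n^{-\beta})D)$ for all $B\in Q$.
\end{claim}

\begin{claim}[Spectral estimate]\label{cl:spec}
Throughout, if the current state is regular then $\|\Psi(A)\|_\infty=O^*(\delta)$.
\end{claim}

\subsection{One-step probabilities and martingale bounds}
Let $S\subseteq E$, and let $\cB\subseteq Q$ consist of blocks that pairwise share at most $r$ points. Write $h\cdot\haz(S,\cB)$ for the probability that the next step covers an edge of~$S$ or chooses a partner of a block of~$\cB$. If the intersections in (R3) have size at most $\eta D$, then inclusion--exclusion gives
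\begin{equation}\label{eq:haz}
\haz(S,\cB)=\sum_{e\in S}(1+x_e)+\sum_{B\in\cB}\frac{|C_B|}D\pm(|S|+|\cB|)^2\eta .
\end{equation}

Let $(\cF_i)$ be the natural filtration and write $\Delta X(i):=X(i+1)-X(i)$. We use the following form of Freedman's inequality~\cite{F}, in which the sum of conditional variances is bounded by~$CV$.

\begin{lemma}\label{lem:freedman}
Let $X$ be an adapted process with $|\Delta X(i)|\le C\le V$ and $\sum_i\E(|\Delta X(i)|\mid\cF_i)\le V$. With probability $1-\e^{-\Omega(\log^2n)}$, for all~$i$,
\[
X(i)=X(0)+\sum_{i'<i}\E(\Delta X(i')\mid\cF_{i'})\pm\sqrt{CV}\log^2n .
\]
\end{lemma}

A variable attached to an edge $e$, or to a block~$B$, matters only while $e\in E$, or $B\in Q$. In the step where this ends we update the variable as if the step were idle, and afterwards we freeze it. We also freeze all variables at the first state that is irregular or violates one of the three claims.

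\subsection{Partner estimates (conditions (R2) and (R3))}
When $p<\delta^5$, Claim~\ref{cl:sparse} and $w\le p\Gamma$ imply (R2) and (R3). So in this subsection assume $p\ge\delta^5$. Then $(pD)^u=n^{bu-o(1)}$ uniformly for $u\le g$. We write $\nu$ for quantities bounded by $n^{-1+o(1)}$.

The intersections in (R3) have size at most $\nu D$. Indeed, $|Y_e\cap Y_f|\le n^{b-1}$. The set $Y_e\cap C_B$ is empty if $e\subset B$, and otherwise Claim~\ref{cl:overlap}(a) applies with a point of $e\setminus B$. For $C_B\cap C_{B'}$ use part~(c) with $u=1$ and $B^*=B'$. This proves~(R3). Part~(c) with $B^*=B$ also gives $|C_B|=|W_1(B)|\pm\nu D$.

To prove (R2), put $\overline W_u(B):=|W_u(B)|/(pD)^u$ and
\[
\err(i):=\max\Bigl\{\max_{e\in E}|x_e|,\ \max_{B\in Q,\,u<g}\Gamma^{-1}\bigl|\overline W_u(B)-\psi_u\bigr|\Bigr\}.
\]
Then $\err(0)=0$ and $|C_B|/D=w\pm(p\Gamma\err+\nu)$. It therefore suffices to show that $\err\le n^{-1/3}$ throughout the present range. For this argument we also freeze the variables when that bound first fails. Before then, $g\overline W_u(B)\le\Gamma$. Abbreviate $\zeta:=(1+p\Gamma)\err+\nu$.

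\emph{Expected changes.} Apply \eqref{eq:haz} to a block of~$Y_e$ with all its edges, then to $e$ alone, and subtract. This shows that the block is lost while $e$ stays uncovered with probability $h(\kappa+w+O(\zeta))$. By~\eqref{eq:deriv},
\[
\E(\Delta x_e\mid\cF_i)=O(h\zeta).
\]
Here and below the Taylor errors are $O^*(h^2)$, which is negligible.

In the same way, a given $F\in W_u(B)$ leaves $W_u(B)$ while $B$ stays available with probability $hu(K+w+O(\zeta))$. A given $F\in W_{u+1}(B)$ enters $W_u(B)$ with probability at most $(u+1)h/D$, with equality unless two of its available blocks are partners. By Claim~\ref{cl:overlap}(d) there are at most $\nu(pD)^{u+1}$ such exceptions. Since $(pD)'=-(K+w)pD$, we obtain
\[
\E(\Delta\overline W_u(B)\mid\cF_i)=h\bigl((u+1)p\,\overline W_{u+1}(B)+O(\Gamma\zeta)\bigr).
\]
Comparing with \eqref{eq:deriv}, each of the variables $x_e$ and $\Gamma^{-1}(\overline W_u(B)-\psi_u)$ has expected change $h\cdot O((g+p\Gamma)\err+\nu)$. Its expected absolute change is at most $hn^{o(1)}$.

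\emph{Largest changes.} Suppose $B^*$ is chosen. If $e\not\subset B^*$, then $Y_e$ loses only blocks of $C_{B^*}$ and of the sets $Y_f$ with $f\subset B^*$, hence at most $\nu D$ blocks. If $B$ stays available, then $|B^*\cap B|<r$. Each $F$ that leaves $W_u(B)$ then uses a point of $B^*\setminus B$ or belongs to an overlap $(B^*,F,F')$. Each $F$ that enters contains~$B^*$. By Claim~\ref{cl:overlap}(a)--(c), $\overline W_u(B)$ changes by at most~$\nu$.

Lemma~\ref{lem:freedman} and a union bound now give, with probability $1-n^{-\omega(1)}$ and up to and including the step of freezing,
\[
\err(i)\le n^{-1/2+o(1)}+\sum_{i'<i}h\cdot O\bigl(g+\e^{-i'h}\Gamma\bigr)\err(i').
\]
By Gronwall's inequality, $\err(i)\le n^{-1/2+o(1)}\delta^{-O(g)}\e^{O(\Gamma)}=n^{-1/2+o(1)}$. Hence (R2) and (R3) hold throughout.

\subsection{Self-correction of the degrees (condition (R1))}
A \emph{walk} of length $j$ from $e$ is a sequence $\pi=(e_0,B_1,e_1,\dots,B_j,e_j)$ with $e_0=e$, where $e_{s-1}$ and $e_s$ are distinct edges of $B_s\in Q$. Let $X_j(e)$ be the number of these walks divided by~$D^j$. Then $X_j=A^j\mathbf1$, so
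\begin{equation}\label{eq:y}
y_j:=A^jx=X_{j+1}/\kappa-X_j .
\end{equation}
Consider a regular state and $j\le M+1$. By (R1) we have $X_j(e)\le(2\kappa)^j=O^*(1)$.

\emph{Expected changes.} Call a walk \emph{proper} if each $B_s$ contains $b$ points outside $e_0\cup B_1\cup\dots\cup B_{s-1}$. By (R3), at most $\delta^4D$ available blocks contain a given $(r+1)$-set. So only $O^*(\delta^4D^j)$ walks from~$e$ are improper. For any walk put
\[
\chi(\pi):=\sum_{s=1}^j\ \sum_{f\subset B_s,\ f\ne e_{s-1}}x_f ,
\]
where $f$ ranges over edges. In a proper walk these $\kappa j$ edges are distinct, and any two blocks share at most $r$ points. By \eqref{eq:haz} and (R2), a proper walk is destroyed while $e$ stays uncovered with probability
\[
h\bigl(j(\kappa+w)+\chi(\pi)+O^*(\delta^4)\bigr).
\]
For an improper walk this probability is $O^*(h)$. The term $j(\kappa+w)$ cancels the change of~$D^{-j}$, so
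\begin{equation}\label{eq:driftX}
\E(\Delta X_j(e)\mid\cF_i)=-hD^{-j}\sum_\pi\chi(\pi)+O^*(h\delta^4),
\end{equation}
where the sum is over all walks of length $j$ from~$e$. The sum of $\chi$ over the one-step extensions of a walk~$\pi$ equals
\[
\kappa D\bigl((1+x_{e_j})\chi(\pi)+(Ax)_{e_j}\bigr).
\]
Inserting this into \eqref{eq:y} and \eqref{eq:driftX}, we get for $j\le M$
\begin{align*}
\E(\Delta y_j(e)\mid\cF_i)&=-hD^{-j}\sum_\pi\bigl((Ax)_{e_j}+x_{e_j}\chi(\pi)\bigr)+O^*(h\delta^4)\\
&=-h\,y_{j+1}(e)+O^*(h\delta^2).
\end{align*}

\emph{Largest changes.} Suppose that a block $B^*\not\supset e$ is chosen. In a destroyed walk let $B_s$ be the first block that becomes unavailable. Then $e_{s-1}\not\subset B^*$, and $B_s$ lies in $Y_{e_{s-1}}\cap C_{B^*}$ or in $Y_{e_{s-1}}\cap Y_f$ for some edge $f\subset B^*$. By (R3) this leaves at most $(K+1)\delta^4D$ choices for~$B_s$. Hence $\Delta X_j(e)=O^*(\delta^4)$. The expected absolute change is $O^*(h)$.

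Initially $y_j=0$. Lemma~\ref{lem:freedman}, with $C=O^*(\delta^4)$ and $V=O^*(1)$, shows that throughout, for all $e\in E$ and $j<M$,
\[
y_j(e)\big|_{\text{step }i}=-h\sum_{i'<i}y_{j+1}(e)\big|_{\text{step }i'}+O^*(\delta^2).
\]
At each earlier step, Claim~\ref{cl:spec} and (R1) give $\sum_j\Psi_jy_j(e)=(\Psi(A)x)_e=O^*(\delta^2)$. We may therefore apply Lemma~\ref{lem:stab} to the $y_j(e)$, viewed as step functions on $[0,ih]$. It yields $x_e=O^*(\delta^2)$ at step~$i$. So (R1), and with it regularity, holds throughout.

Finally, in a regular state $\E(\Delta|E|\mid\cF_i)=-Kh|Q|/D=-h(1\pm\delta)|E|$. As long as $|E|/(p\binom nr)\le2$, this ratio has expected changes $O(h\delta)$, expected absolute changes $O(h)$, and changes $O(1/n)$. By Lemma~\ref{lem:freedman} it stays $1+O(\delta\log n)$. This proves Theorem~\ref{thm:main}, assuming the three claims.

\subsection{Auxiliary results: Upper bounds on extensions}\label{sec:aux}
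\begin{lemma}\label{lem:prob}
Let $S$ be a set of edges and $\cA,\cB$ be sets of blocks, with $|S|+|\cA|+|\cB|\le\delta^{-2}$. Suppose that the blocks of~$\cB$ pairwise share at most $r$ points. At every step $i\le i_0$,
\begin{align}
\Pr(\cR_i,\ S\subseteq E,\ \cB\subseteq Q)&\le\e^{3\delta(|S|+|\cB|)\log n}\,p^{|S|}q^{|\cB|},\label{eq:prob1}\\
\Pr(\cR_i,\ S\subseteq E,\ \cA\subseteq\cH_i)&\le(2p)^{|S|}(\e^\Gamma/N)^{|\cA|}.\label{eq:prob2}
\end{align}
\end{lemma}
\begin{proof}
In a regular state with $S\subseteq E$ and $\cB\subseteq Q$, \eqref{eq:haz} gives $\haz(S,\cB)\ge|S|(1-2\delta)+|\cB|(w-2\delta)$. Multiplying the one-step survival probabilities and using $q'=-wq$ gives~\eqref{eq:prob1}.

For \eqref{eq:prob2} we may assume that the blocks of $\cA$ are edge-disjoint and contain no edge of~$S$. Prescribe the distinct times $t_B$ at which the blocks $B\in\cA$ are chosen. The step at time $t_B$ contributes a factor of at most $h/D(t_B)$. In every other step, the edges of $S$ and of the blocks still to be chosen must survive. If there are $s$ such edges, this contributes at most $\e^{-h(1-2\delta)s}$. Since $hK\delta^{-2}=o(1)$, the product is at most
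\[
(2p)^{|S|}\prod_{B\in\cA}\frac{2h\,p(t_B)^K}{D(t_B)}=(2p)^{|S|}\prod_{B\in\cA}\frac{2h\,p(t_B)}{Nq(t_B)} .
\]
Now sum over the times, using $\sum_{i\ge0}h\e^{-ih}\le2$ and $1/q\le\e^{\Gamma/2}$.
\end{proof}

A \emph{template} consists of a point set~$V$, a root set $R\subseteq V$, a family $S$ of $r$-subsets of~$V$, and families $\cA,\cB$ of $k$-subsets of~$V$. Given an injection $R\to[n]$, let $X$ count its extensions to injections $V\to[n]$ that map $S$ into~$E$, $\cA$ into~$\cH$, and $\cB$ into~$Q$. For $R\subseteq U\subseteq V$ set
\[
\mu(U):=n^{|V\setminus U|}\cdot n^{-b|\{B\in\cA:\,B\not\subseteq U\}|}\cdot p^{|\{e\in S:\,e\not\subseteq U\}|}.
\]

\begin{lemma}\label{lem:ext}
The following hold throughout, for all injections of the roots.
\begin{itemize}
\item[(i)] For all templates with $\cB=\varnothing$ and $|V|+|S|+|\cA|=O(g)$, we have $X=O^*(\max_U\mu(U))$.
\item[(ii)] Fix a template with $\cA=\varnothing$ in which no member of $S$ lies inside~$R$. Suppose that each block of~$\cB$ shares at most $r$ points with~$R$, and at most $r$ points with each other block. If $\mu(U)\le n^{-\beta}\mu(R)$ for all $U\ne R$, then $X\le(1+\sqrt\delta)\mu(R)q^{|\cB|}$.
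\end{itemize}
\end{lemma}
\begin{proof}
Expand $X^s$ as a sum over sequences of $s$ injections. Classify each injection by the set $U\supseteq R$ consisting of the roots and the points mapped into the image of an earlier injection. There are at most $(s|V|+1)^{|V|}$ choices for $U$ together with the values on~$U$, and at most $n^{|V\setminus U|}$ choices for the other values. Edges and blocks not contained in~$U$ have images that did not occur earlier. We keep only the requirements on these.

For (i) take $s=\lceil\log^2n\rceil$. Then \eqref{eq:prob2} gives $\E(\mathbf1_{\cR_i}X^s)\le(O^*(\max_U\mu(U)))^s$. By Markov's inequality the asserted bound fails with probability at most~$\e^{-s}$. This allows a union bound over the $n^{O(g)}$ choices of step, template and roots.

For (ii) take $s=\lceil1/\delta\rceil$, and also drop the requirements on blocks whenever $U\ne R$. The remaining blocks pairwise share at most $r$ points, so \eqref{eq:prob1} gives
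\[
\E(\mathbf1_{\cR_i}X^s)\le\Bigl((1+O(\delta\log n))\mu(R)q^{|\cB|}+s^{O(1)}n^{-\beta}\mu(R)\Bigr)^s .
\]
As $s$ and $1/q$ are $n^{o(1)}$, the second term is absorbed by the error in the first. The failure probability is thus $\exp(-\Omega(\delta^{-1/2}))=n^{-\omega(1)}$.
\end{proof}

\subsubsection{Overlap estimates: Proof of Claim~\ref{cl:overlap}}
The objects being counted have $g^{O(g)}$ isomorphism types, where a type also records which blocks are chosen. For each type that occurs we apply Lemma~\ref{lem:ext}(i), with $S=\varnothing$ and with $\cA$ the chosen blocks. We must show $\mu(U)\le n^{bu-1}$.

In (a) and (b) the root set strictly contains~$B$, and at most $u$ available blocks are not inside it. If $U\ne V(F)$, then $\log_n\mu(U)\le\phi_F(U)+bu\le bu-1$ by Lemma~\ref{lem:phi}. If $U=V(F)$, then $\mu(U)=1$.

Now consider an overlap $(B^*,F,F')$, and let $B'$ be the second available block of~$F'$. The root set is $B\cup B^*$ in~(c) and $B$ in~(d). Put
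\[
U_1:=U\cap V(F),\qquad U_2:=(U\cup V(F))\cap V(F'),
\]
so that $B\subseteq U_1$ and $B^*\cup B'\subseteq U_2$. The blocks of $F'$ not inside $U_2$ are chosen and do not belong to~$F$. Let $c$ count the chosen blocks of $F'\setminus F$ that lie inside $U_2$ but not inside~$U$. Then
\[
\log_n\mu(U)\le\phi_F(U_1)+bu+\phi_{F'}(U_2)-bc ,
\]
and the term $bu$ can be omitted if $U_1=V(F)$. By Lemma~\ref{lem:phi} we are done unless $U_1=B$, $\phi_F(B)=0$ and $c=0$. We show that this case is impossible.

Note that $\phi_F(B)=0$ means $|V(F)|=b|F|+r$. Let $F_1:=F'\cap(F\setminus\{B\})$ and $F_2:=F'\setminus F_1$. Then $B'\in F_1$. By minimality $F'\not\subseteq F$, so $F_2$ contains a block outside~$F$. Since $c=0$, every block of $F_2$ lies inside~$U$, and therefore $V(F_1)\cap V(F_2)\subseteq B$. Hence
\[
|V(F')|=|V(F_2)|+|V(F_1)\setminus B|+|(V(F_1)\cap B)\setminus V(F_2)|.
\]
By \eqref{eq:minimal} for~$F'$, the first term is at least $b|F_2|+r$, with equality only if $|F_2|=1$. By \eqref{eq:minimal} for $F_1\cup\{B\}\subseteq F$ and the value of $|V(F)|$, the second is at least $b|F_1|$, with equality only if $F_1=F\setminus\{B\}$. As $F'$ is dense, both equalities hold and the third term vanishes. So $F_2$ is a single block $B''\notin F$ that contains $B\cap V(F\setminus\{B\})$. By~\eqref{eq:minimal} this last set has size
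\[
k+|V(F\setminus\{B\})|-|V(F)|\ge r+1 .
\]
Since $B$ is available, $B''$ is not chosen. Thus $B''=B^*$, which contradicts the assumptions of both (c) and~(d).\qed

\subsubsection{Sparsity estimates: Proof of Claim~\ref{cl:sparse}}
For $1\le a\le b$, \eqref{eq:convex} and \eqref{eq:p} give
\begin{equation}\label{eq:partial}
n^{b-a}p^{K-\binom{r+a}r}\le(n^bp^\kappa)^{1-a/b}\le n^{-\beta}n^bp^\kappa=O^*(n^{-\beta}D).
\end{equation}
For the first assertion, apply Lemma~\ref{lem:ext}(i) to the edges of one block rooted at $r+1$ points. The values of $\mu$ are then the left-hand sides of~\eqref{eq:partial}.

For the second we bound $|W_1(B)|$. The template is an obstruction $F$ rooted at~$B$, with a second distinguished block~$B'$, where $\cA=F\setminus\{B,B'\}$ and $S$ consists of the edges of~$B'$. If $B'\subseteq U$, then $\mu(U)=n^{\phi_F(U)}\le1$. Otherwise
\[
\mu(U)=n^{\phi_F(U)+b}p^{K-\binom cr},\qquad\text{where }c:=|B'\cap U|.
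\]
If $U=B$, then $c<r$ and $\mu(U)\le n^bp^K=O^*(pD)$. If $U\ne B$ and $c\le r$, then $\mu(U)\le n^{b-1}p^\kappa$ by Lemma~\ref{lem:phi}. If $c=r+a$ with $a\ge1$, then $\phi_F(U)\le\phi_F(U\cup B')+(b-a)-b\le-a$, and \eqref{eq:partial} applies.\qed

\subsubsection{Spectral estimate: Proof of Claim~\ref{cl:spec}}
Consider a regular state. Let $\Omega$ be the set of injections $\sigma:[k]\to[n]$ whose image is available, with the uniform probability measure. For $I\subseteq[k]$ let $\Pi_I$ be conditional expectation given~$\sigma|_I$. It is an orthogonal projection in $L^2(\Omega)$. Put $m:=\lceil r/\beta\rceil+2$ and $\gamma:=\delta^{1/(4m)}$. We first show that, for distinct $r$-sets $I,J\subset[k]$,
\begin{equation}\label{eq:proj}
\|\Pi_I\Pi_J-\Pi_{I\cap J}\|_{2\to2}=O(\gamma).
\end{equation}

\emph{Counting chains.} Fix a value of $\sigma|_{I\cap J}$, with image~$L$, and let $\cE$ be the set of values of $\sigma|_I$ that extend it. The operator $T:=\Pi_I\Pi_J\Pi_I$ acts as a reversible Markov chain on~$\cE$. To make $m$ steps from $e\in\cE$, choose $\sigma_1$ uniformly with $\sigma_1|_I=e$. Then choose $\sigma_2,\dots,\sigma_{2m}$, each uniformly subject to agreeing with its predecessor on $J,I,J,\dots,J$ in turn. The endpoint is $f:=\sigma_{2m}|_I$. Call the sequence a \emph{chain} if every $\sigma_s$ introduces $b$ new points. By (R1) and (R3), this fails with probability $O(\delta^4)$.

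Chains from $e$ to $f$ are counted by a template with root set $R=e\cup f$, where $\cB$ consists of the $2m$ blocks and $S$ of their $2m\kappa-1$ edges other than $e,f$. There are $2mb-r+|L|$ non-root points, so
\[
\mu(R)q^{|\cB|}=\frac{(n^bp^\kappa q)^{2m}}{pn^{r-|L|}} .
\]
Each point outside $L$ lies in one block or in two consecutive blocks. The points of $e\setminus L$ lie only in the first block, and those of $f\setminus L$ only in the last.

We check the condition on $\mu$ in Lemma~\ref{lem:ext}(ii). Let $U$ contain $v\ge1$ non-root points and $s$ members of~$S$. By~\eqref{eq:p},
\begin{equation}\label{eq:ratio}
\mu(R)/\mu(U)=n^vp^s\ge n^{(1-\beta)(v-\alpha s)+\beta v}.
\end{equation}
Traverse the chain starting from~$e$. A block that introduces $a$ points of $U$ introduces at most $\binom{r+a}r-1\le a/\alpha$ edges inside~$U$. Hence $\alpha s\le v+r$, and if $v\ge m-1$ then \eqref{eq:ratio} is at least~$n^\beta$. If $v\le m-2$, then one of the $2m-2$ inner blocks meets $U$ only in~$L$, and so has no edge inside~$U$. Traversing the chain from both ends towards this block gives $\alpha s\le v$. Again \eqref{eq:ratio} is at least~$n^\beta$.

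\emph{Mixing.} Each chain has probability at most $(b!(1-\delta)D)^{-2m}$. By Lemma~\ref{lem:ext}(ii), chains therefore contribute at most $(1+O(\sqrt\delta))/(pn^{r-|L|})$ to $T^m(e,f)$. The same lemma, applied to one edge rooted at~$L$, gives $|\cE|\le(1+\sqrt\delta)pn^{r-|L|}$, since $np\ge n^{1/2}$. Thus each row of $T^m$ is within $O(\sqrt\delta)$ of the uniform distribution on $\cE$ in total variation.

It follows that $T^m$ multiplies the oscillation of any function on $\cE$ by at most $O(\sqrt\delta)$. So every nonconstant eigenfunction of $T$ on $\cE$ has eigenvalue $O(\gamma^2)$. As this holds for each value of $\sigma|_{I\cap J}$, we get $\|T-\Pi_{I\cap J}\|_{2\to2}=O(\gamma^2)$. The operator in \eqref{eq:proj} times its adjoint is $T-\Pi_{I\cap J}$, and \eqref{eq:proj} follows.

\emph{Locating the spectrum.} Let $\tilde A_{ef}:=A_{ef}/(1+x_e)$. This matrix is self-adjoint with respect to the weights~$|Y_e|$. Let $y$ be a real eigenvector with eigenvalue~$\theta$. For $r$-sets $J\subset[k]$ put $y^J(\sigma):=y(\sigma(J))$, and scale $y$ so that these functions have norm~$1$. Their sum $\varphi$ satisfies
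\begin{equation}\label{eq:lift}
\Pi_I\varphi=(1+\theta)y^I\qquad\text{for every $r$-set }I\subset[k].
\end{equation}
Since $\Omega$ is invariant under permutations of~$[k]$, we have $\Pi_{I\cap J}y^I=\Pi_{I\cap J}y^J$. So \eqref{eq:lift} and \eqref{eq:proj} give
\[
\theta=\sum_{J\ne I}\langle y^I,\Pi_I\Pi_Jy^J\rangle=\sum_{J\ne I}\|\Pi_{I\cap J}y^I\|^2+O(\gamma)\ge-\tfrac12 .
\]
By \eqref{eq:lift}, $\varphi$ is then a nonzero eigenvector of $\Sigma:=\sum_{|I|=r}\Pi_I$ with eigenvalue $1+\theta$.

For $K$ commuting projections, the product $\Sigma(\Sigma-1)\cdots(\Sigma-K)$ would vanish identically. By~\eqref{eq:proj}, our projections commute up to errors of norm $O(\gamma)$. Expanding the product and reordering each of its boundedly many terms shows that it has norm $O(\gamma)$. Applying it to $\varphi$ and dividing by $1+\theta$ gives
\[
\theta(\theta-1)\cdots(\theta-\kappa)=O(\gamma).
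\]
Consequently
\[
\|\Psi(\tilde A)\|_\infty\le2n^{r/2}\bigl(O(\gamma)\bigr)^{(\log\log n)^3}\le\delta .
\]
Finally $\|A-\tilde A\|_\infty\le\kappa\delta$. Replacing the $M$ linear factors of $\Psi(\tilde A)$ one at a time yields $\|\Psi(A)\|_\infty\le\e^{O(M)}\delta=O^*(\delta)$.\qed

\section{The last steps: Proof of Theorem~\ref{thm:top}}\label{sec:last}
In this section $\cH,E,Q,A,p,q,D$ refer to step~$i_0$. Thus
\[
D^{400}=(1+o(1))n^{1/\kappa},\qquad p=O^*(D^{-399}),\qquad q=(1+o(1))\e^{-\Lambda_g}.
\]
The rest of the process can be generated by giving the blocks of $Q$ independent uniform times in $[0,D]$, and choosing each block at its time if it is still available. We analyse this by the method of~\cite{K,OAI}. We give full details, because some obstructions are still present and our error $\delta$ is larger than the general theorem of~\cite{K} allows.

\subsection{Obstructions and cycles are rare}
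Call $B\in Q$ \emph{risky} if it belongs to an obstruction contained in $\cH\cup Q$. A block that is not risky is chosen unless a block chosen earlier covers one of its edges. A \emph{cycle} of length $l\ge2$ is a walk with $e_l=e_0$ whose edges and blocks are otherwise distinct. Let $\operatorname{cyc}_l$ be the number of these.

\begin{lemma}\label{lem:rare}
Whp there are at most $|E|D^{-50}$ risky blocks, and $\operatorname{cyc}_l=O(|E|(2KD)^lD^{-50})$ uniformly in $l\ge2$.
\end{lemma}
\begin{proof}
We take expectations on the event $\cR_{i_0}$, and recall that whp $|E|=\Theta(pn^r)$. There are $O^*(n^rN^j)$ obstructions with $j$ blocks. One that is contained in $\cH\cup Q$ has $u\ge2$ available blocks. By \eqref{eq:prob2}, the expected number of risky blocks is
\[
O^*\Bigl(n^r\max_{u\ge2}(Np^K)^u\Bigr)=O^*(pn^r\cdot pD^2).
\]
Markov's inequality gives the first assertion.

Suppose that the blocks of a cycle contain $v$ points and $s$ edges in total. We claim that $v-r-\alpha(s-1)<0$. Start from~$e_0$, where this quantity is zero, and add $B_1,\dots,B_l$ in order. A block with $r+a$ old points changes it by at most
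\[
b-a-\alpha\Bigl(K-\tbinom{r+a}r\Bigr)=\alpha\Bigl(\tbinom{r+a}r-1\Bigr)-a\le0 .
\]
If all changes are zero, then by \eqref{eq:convex} each block has $b$ new points or has no new edge. The block $B_l$ contains two old edges, so there is a first block $B_j$ without a new edge. Let $z$ be a most recently added point of~$B_j$, added with $B_{j'}$ say. Up to that stage, each new edge of a block contains one of its new points. Hence every edge of $B_j$ through $z$ was added with~$B_{j'}$. As $r\ge2$, this forces $B_j=B_{j'}$, a contradiction.

The quantity in the claim is a multiple of $1/\kappa$, and $s-1\le\kappa l$. For $l\le100$, \eqref{eq:prob2} therefore bounds the expected number of cycles of a given type by
\[
O(n^vp^s)=O\bigl(pn^r\cdot n^{-1/\kappa}(n^\alpha p)^{\kappa l}\bigr)=O^*(pn^rD^{-300}).
\]
So whp $\sum_{l\le100}\operatorname{cyc}_l\le|E|D^{-100}$.

Now $\tr((DA)^{100})$ counts the closed walks of length~$100$. Each traces a subgraph of the incidence graph between $E$ and~$Q$. By the last bound and (R1), only $O(|E|)$ of them trace a subgraph containing a cycle. The others trace a tree. They then use each of their blocks at least twice, so there are $O(|E|D^{50})$ of them. The matrix $DA$ is symmetric with spectral radius at most $2KD$. For $l>100$ this gives $\operatorname{cyc}_l\le\tr((DA)^l)\le(2KD)^{l-100}\cdot O(|E|D^{50})$.
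\end{proof}

From now on we condition on a state that satisfies the conclusions of Theorem~\ref{thm:main} and Lemma~\ref{lem:rare}.

\subsection{Survival probabilities on the tree}
For $e\in E$ we define a rooted tree~$\mathbb T_e$. Its nodes at depth $l\ge1$ are the sequences $(e_0,B_1,\dots,e_{l-1},B_l)$ obtained by deleting the last edge of a walk from $e$ in which consecutive blocks differ. Such a node has \emph{label}~$B_l$ and is \emph{entered through}~$e_{l-1}$. Its children are its one-step extensions, of which there are at most $2KD$.

Give the root time~$D$, and give the other nodes independent uniform times in $[0,D]$. A node is \emph{open} if none of its children with a smaller time is open. This is well defined, because almost surely there is no infinite path with decreasing times.

Let $\rho_{B,e}(s)$ be the probability that a node with label~$B$, entered through~$e$, is open and has time below~$s$. Let $\xi_e(s):=\prod_{B\in Y_e}(1-\rho_{B,e}(s))$, so that the root of $\mathbb T_e$ is open with probability~$\xi_e(D)$. By independence of subtrees,
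\begin{equation}\label{eq:rho}
\rho_{B,e}'(s)=\frac1D\prod_{f\subset B,\,f\ne e}\ \prod_{B'\in Y_f\setminus\{B\}}(1-\rho_{B',f}(s)).
\end{equation}
Put $\xi(s):=(1+\kappa s)^{-1/\kappa}$, which solves $\xi'=-\xi^K$.

\begin{lemma}\label{lem:tree}
Uniformly for $s\in[0,D]$, we have $\xi_e(s)=(1+o(1))\xi(s)$ and $\rho_{B,e}(s)=o(1)$.
\end{lemma}
\begin{proof}
Let $v_e:=\log(\xi_e/\xi)$. Consider the longest initial interval on which all $|v_e|\le\sqrt\delta$ and all $\rho_{B,e}\le\delta$. There \eqref{eq:rho} reads
\[
\rho_{B,e}'=\frac{\xi^\kappa}D\Bigl(1+\sum_{f\subset B,\,f\ne e}v_f+O(\delta)\Bigr).
\]
Integrating gives $\rho_{B,e}=O(\log D/D)=o(\delta)$. In the variable $\tau:=-\log\xi(s)\le\log n$, which satisfies $d\tau/ds=\xi^\kappa$, we obtain from (R1) that
\[
\frac{dv_e}{d\tau}=1-\xi^{-\kappa}\sum_{B\in Y_e}\frac{\rho_{B,e}'}{1-\rho_{B,e}}=-(Av)_e+O(\delta).
\]
Since $\|\Psi(A)\|_\infty=O^*(\delta)$, Lemma~\ref{lem:stab} applies to $y_j:=(A^jv)_e$ with $\eta=O^*(\delta)$. So $v_e=O^*(\delta)=o(\sqrt\delta)$. By continuity the interval is all of $[0,D]$.
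\end{proof}

\subsection{Coupling the tree with the process}
To \emph{test} a node, reveal the times of all its children. Then test the children whose times are smaller than its own, in increasing order of time, until one is found to be open. The node is open exactly if none is found. Call a test of the root \emph{clean} if the revealed nodes have distinct labels, none of them risky.

Suppose we run this procedure with each node inheriting the actual time of its label, and abort as soon as it is not clean. Until it aborts, it has the same law as on the independent tree. If it is clean, then a tested node is declared open exactly when the process chooses its label. This follows by induction on the order in which tests finish. Indeed, consider a tested node with label~$B$, entered through~$f$. The earlier blocks containing $f$ label siblings that were already found not to be open. All other blocks sharing an edge with $B$ label its children. Similarly, the root is declared open exactly when $e$ is never covered.

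\begin{lemma}\label{lem:clean}
Choose two independent uniform edges of~$E$, and test the roots of their trees using independent times. With probability $1-O(D^{-9})$, both tests are clean and they reveal no common label.
\end{lemma}
\begin{proof}
Put $P(0):=1$, and for $l\ge1$ put
\[
P(l):=\frac1{(l-1)!}\Bigl(\frac2D\int_0^D\xi^\kappa\Bigr)^{l-1}=\frac1{(l-1)!}\Bigl(\frac{2\log(1+\kappa D)}{\kappa D}\Bigr)^{l-1}.
\]
Since $K/\kappa\le3/2$,
\begin{equation}\label{eq:sumP}
\sum_{l\ge0}(4KD)^lP(l)=O(D^{13}).
\end{equation}

Consider two nodes of one tree, possibly equal. The non-root nodes on their paths to the root split into a common part and two remainders, of sizes $l_1,l_2,l_3\ge0$. Suppose both nodes are tested. If a parent and its child lie in the same part, then the child has the smaller time, say~$s$, and none of its siblings with time below $s$ is open. Given the times on the two paths, these conditions on siblings concern disjoint subtrees. By Lemma~\ref{lem:tree}, each holds with probability at most $2\xi(s)^\kappa$. Integrating over decreasing times in each part gives
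\begin{equation}\label{eq:tested}
\Pr(\text{both nodes are tested})\le P(l_1)P(l_2)P(l_3).
\end{equation}

A given block labels at most $K(2KD)^l$ nodes of depth $l+1$ in all the trees together. Such a node is revealed only if its parent is tested. By \eqref{eq:sumP} and \eqref{eq:tested}, a test from a random edge reveals the block with probability $O(D^{13}/|E|)$. So a risky label appears with probability $O(D^{-37})$. The two tests share a label with probability $O(|Q|D^{26}/|E|^2)=O(D^{27}/|E|)$, which is $O(D^{-9})$ since $|E|\ge n$.

It remains to exclude two revealed nodes of one tree with the same label. Let $l_1,l_2,l_3$ be the sizes associated with their parents, and let $l:=l_1+l_2+l_3$. Take the union of the paths from the root to the two nodes, and insert the entering edges as vertices. The result is a tree with at most $l+2$ block vertices and at most $l+2$ edge vertices. Given $l_1,l_2,l_3$, it has $O(1)$ possible shapes.

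The path between the two nodes maps to a non-backtracking walk in the incidence graph whose ends coincide. Hence some subpath maps to a cycle, say with $a\ge2$ blocks. We choose the position of this subpath, then its image, and then the images of the remaining vertices. Each remaining block vertex has at most $2D$ choices, and each remaining edge vertex at most~$K$. By Lemma~\ref{lem:rare}, the number of such pairs of nodes in all the trees together is at most
\[
O\bigl((l+2)^2\bigr)\cdot\max_a\ \operatorname{cyc}_a\cdot(2KD)^{l+2-a}=O\bigl(|E|(4KD)^lD^{-48}\bigr).
\]
Multiply by \eqref{eq:tested}, divide by~$|E|$, and sum using~\eqref{eq:sumP}. The total is $O(D^{39-48})$.
\end{proof}

Let $Z$ be the number of edges that are never covered. Lemmas~\ref{lem:tree} and~\ref{lem:clean} give
\[
\E\bigl((Z/|E|)^j\bigr)=(1+o(1))\xi(D)^j+O(D^{-9})\qquad\text{for }j=1,2 .
\]
The last term is negligible because $\xi(D)^2\ge1/(1+\kappa D)$. By Chebyshev's inequality, whp
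\[
Z=(1+o(1))|E|\,\xi(D)=(1+o(1))\,p\binom nr(\kappa Np^\kappa q)^{-1/\kappa}=(1+o(1))\binom nr\biggl(\frac{\e^{\Lambda_g}}{\kappa N}\biggr)^{1/\kappa}.
\]
This completes the proof of Theorem~\ref{thm:top}.\qed

\section{Concluding remarks}\label{sec:concl}
We first explain why the range of the formula in Theorem~\ref{thm:triples} is asymptotically optimal. It suffices to show that $\Lambda_g\ge g^g\e^{-O(g)}$ for triple systems and large~$g$. Indeed, for $\ell\ge(1+\eps)\log\log n/\log\log\log n$ this gives $\Lambda_{\ell-2}\ge(\log n)^{1+\eps-o(1)}$, so that $c_\ell n^{3/2}>\binom n2$.

Take the configuration model for a cubic bipartite graph with $g$ vertices on each side, and view one side as triples on the other. With probability bounded away from zero, the graph is simple and has no $4$-cycle (see, e.g.,~\cite{MWW}). The probability that some $j$ of the triples lie within $j+2$ points is at most
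\[
\binom gj\binom g{j+2}\binom{3j+6}6\Big/\binom{3g}{3j}=O\Bigl(j^6g^2\Big/\binom gj\Bigr),
\]
and the sum of this over $3\le j\le g-10$ is $o(1)$. The whole family is dense. So with probability bounded away from zero it contains an obstruction with $j>g-10$ triples. There are at most $\lambda_jg^{j+2}$ such obstructions on the $g$ points, and each appears with probability at most $g^j\e^{O(g)}(3g-3j)!/(3g)!=g^{-2g}\e^{O(g)}$. The lower bound on $\Lambda_g$ follows.

This argument does not determine the number of uncovered pairs for larger~$\ell$. In that range the predicted degree $D$ drops below $1$ while $p$ is still $1-o(1)$. This suggests an abrupt transition, which we have not proved.

\begin{conjecture}
Fix $\eps>0$ and let $\ell\ge(1+\eps)\log\log n/\log\log\log n$. Then whp the high-girth triple-process ends with only $o(n^2)$ triples.
\end{conjecture}

\end{document}
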